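\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\X}{\mathbb X}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Sym}{\operatorname{Sym}}

\begin{document}

\title[The cubic moment down to the Planck scale]
{The cubic moment of Hecke--Maass cusp forms\\ down to the Planck scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\phi$ be a Hecke--Maass cusp form for $\SL(2,\Z)$ with spectral parameter $T$.
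We prove unconditionally that the mean of $\phi^3$ decays, with a power saving, on
almost every ball of radius at least $T^{-1+\eps}$. The exponent $-1$ is optimal.
This follows from a bound for the weighted cubic moment that is uniform in the weight.
The same bound determines the exact rate of decay, $T^{-\alpha+o(1)}$, against the
class of $\alpha$-H\"older weights for $\alpha\le1/3$. The proof combines the Fourier
expansion of $\phi$, an entropy argument for wave packets, and the two-ends
Furstenberg estimate in the plane.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The cubic moment at small scales}

Let $\X=\SL(2,\Z)\backslash\mathbb H$, with measure $\mathrm d\mu=y^{-2}\mathrm dx\dd y$.
Let $\phi$ be a real valued Hecke--Maass cusp form on $\X$ with $\|\phi\|_2=1$ and
Laplace eigenvalue $1/4+T^2$. According to Berry's random wave model \cite{Berry}, the
values of $\phi$ should become Gaussian as $T\to\infty$, so the cubic moment
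$\int_\X\psi\phi^3\dd\mu$ should tend to zero. Watson \cite{Watson} proved the bound
$T^{-1/6+\eps}$ for $\psi=1$. Huang \cite[Theorem 1.1]{Huang} obtained
$T^{-1/12+\eps}$ for any fixed $\psi\in C_c^\infty(\X)$ from moments of $L$-functions.
Wang--Zhang \cite{WZ} recently improved this to $T^{-1/6}$ by a local argument that
uses only curvature. For Eisenstein series, Guo \cite{Guo} proved $T^{-1/3+\eps}$.

In these results the weight is fixed. The model predicts more: the positive and
negative values of $\phi^3$ should already cancel in regions only a little larger than
the wavelength $1/T$, the Planck scale. For the second moment, statements of this kind
were deduced from the generalized Lindel\"of hypothesis (GLH) by Young \cite{Young},
for balls of radius at least $T^{-1/3+\eps}$, and by Humphries \cite{Humphries}, for
almost every ball of radius at least $T^{-1+\eps}$. We treat the cubic moment in the
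whole range, with no hypothesis.

We view functions on $\X$ as invariant functions on $\mathbb H$ and write
\[
 [\psi]_\alpha=\sup_{z\ne z'}\frac{|\psi(z)-\psi(z')|}{d(z,z')^\alpha},
\]
where $d$ is the hyperbolic distance.

\begin{theorem}\label{thm:main}
For every $\eps>0$ and every bounded continuous function $\psi$ on $\X$,
\[
 \int_\X\psi\,\phi^3\dd\mu\ll_\eps
 T^\eps\big(T^{-1/3}\|\psi\|_\infty+T^{-1/2}[\psi]_{1/2}\big).
\]
\end{theorem}

The constant depends only on $\eps$. So $\psi$ may depend on $\phi$, and it need not
have compact support. Let $A_rf(z)$ be the mean of $f$ over the ball in $\mathbb H$
with centre $z$ and radius $r$.

\begin{theorem}\label{thm:balls}
Uniformly for $0<r\le1$,
\[
 \int_\X|A_r(\phi^3)|\dd\mu\ll_\eps T^\eps\big(T^{-1/3}+(Tr)^{-1/2}\big).
\]
If $r\le T^{-1-\eps}$, the left side is at least $(3/\pi)^{1/2}-o(1)$.
\end{theorem}

Thus for $r\ge T^{-1+\eps}$ the mean $A_r(\phi^3)(z)$ is bounded by a negative power
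of $T$, outside a set of centres whose measure is a negative power of $T$. This range
of $r$ is optimal up to $T^\eps$. For rough weights the rate of decay is optimal as well.

\begin{corollary}\label{cor:holder}
Fix $0<\alpha\le1/3$. As $T\to\infty$,
\[
 \sup\Big\{\Big|\int_\X\psi\,\phi^3\dd\mu\Big|:\ \|\psi\|_\infty+[\psi]_\alpha\le1\Big\}
 =T^{-\alpha+o(1)}.
\]
\end{corollary}

\begin{remark}
A bounded weight that varies on the scale $1/U$ has $[\psi]_{1/2}\ll U^{1/2}$. For
$U\ge T^{1/3}$, Theorem \ref{thm:main} then gives $T^\eps(U/T)^{1/2}$. This is the
strength one expects from the spectral method of \cite{Huang} under GLH. Indeed,
$\psi\phi$ has its spectrum within about $U$ of $T$, this window contains about $TU$
forms $\phi_j$, and GLH gives $\langle\phi^2,\phi_j\rangle\ll T^{-1+\eps}$ there.
For $U\le T^{1/3}$, and in particular for the weights in \cite{Huang} and \cite{WZ},
our bound is $T^{-1/3+\eps}$. Smooth local means of $\phi^3$ therefore decay at
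\emph{every} centre once the radius exceeds $T^{-1/6+\eps}$.
\end{remark}

\begin{remark}
The factor $T^{-1/2}$ in Theorem \ref{thm:main} cannot be replaced by a smaller power;
see \S\ref{sec:end}. However, the random wave model suggests that the true size of the
integral in Theorem \ref{thm:balls} is $(Tr)^{-1}$, and we do not prove this. By
Watson's formula, any power saving in the term $T^{-1/3}$ would break the Weyl bound
for $L(1/2,\phi\times\phi\times\phi)$.
\end{remark}

\subsection{A trilinear moment of wave packet coefficients}

Put $N=T^{1/3}$. Given a real window $\gamma\in C_c^\infty(\R)$, a width
$\rho\in[T^{-1/2},1]$ and $P=(w,\xi,\theta)\in\R\times\R/\Z\times\R$, define the wave packet
\[
 \varphi_{\rho,P}(n)=(\rho T)^{-1/2}\gamma\Big(\frac{n/T-w}{\rho}\Big)
 e\Big(\xi n+\frac{\theta(n-Tw)^2}{2T}\Big),\qquad n\in\Z.
\]
We call $w$, $\xi$, $\theta$ its centre, frequency and slope. For a sequence $a$ with
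values in a Hilbert space, whose norm we denote by $|\cdot|$, let
\[
 \langle a,\varphi\rangle=\sum_n a(n)\overline{\varphi(n)},\qquad
 \|a\|_k=\Big(\frac1T\sum_n|a(n)|^k\Big)^{1/k}.
\]

Let $\Pi=\{w\in\R^3:w_1+w_2+w_3=0\}$, with coordinates $w_1,w_2$. Let $S$ be a smooth
real function on a neighbourhood of a compact set $K\subset\Pi$, with
\begin{equation}\label{eq:nondeg}
 \partial_1\partial_2(\partial_1-\partial_2)S\ne0 .
\end{equation}
Define $\theta_j(w)$ by $\operatorname{Hess}S=-\sum_{j=1}^3\theta_j\,\mathrm dw_j^2$.
Let $\cM$ be the set of $(w,\xi)\in K\times(\R/\Z)^3$ such that
$\xi_j=\xi_3-\partial_jS(w)$ for $j=1,2$, with the measure
$\mathrm dw_1\dd w_2\dd\xi_3$. These notions, and \eqref{eq:nondeg}, are symmetric in
the three indices. Our main technical result is the following.

\begin{theorem}\label{thm:tri}
Fix $S$, $K$ and a window for each $j=1,2,3$. For sequences $a_j$ with values in
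Hilbert spaces,
\[
 \mathcal I:=\int_\cM\prod_{j=1}^3
 \big|\langle a_j,\varphi_{1/N,(w_j,\xi_j,\theta_j(w))}\rangle\big|
 \ll_\eps T^\eps\prod_{j=1}^3\|a_j\|_6 .
\]
\end{theorem}

The absolute values and the vector valued coefficients are what allow the weight in
Theorem \ref{thm:main} to oscillate. Theorem \ref{thm:tri} does not follow from
H\"older's inequality, since the third moment of one factor can be a power of $T$. We
must show that the factors are seldom large together. To do so, we trace each large
coefficient back through packets of decreasing width. The traces of two sequences form
a random incidence between a point and a curve. Its entropy is a Lipschitz function of
two scale parameters, which we bound below by incidence geometry.

Several ideas come from earlier work. Ki \cite{Ki} bounded $\|\phi\|_4$ using only the
oscillation of the Bessel functions and the size of the Hecke eigenvalues, and we use
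the Fourier expansion in the same spirit. Wang--Zhang \cite{WZ} showed that curvature
makes the phase of the cubic moment nondegenerate, and they also used bilinear
estimates on small balls. Condition \eqref{eq:nondeg} is the one under which Li
\cite{XCLi} and Gressman--Xiao \cite{GX} proved the decay exponents $1/6$ and $1/4$ for
trilinear oscillatory integrals. The use of Furstenberg estimates \cite{OS,RW} for wave
packets follows Wang--Wu \cite{WW1}. The encoding of multiscale information by
Lipschitz functions is taken from Keleti--Shmerkin \cite{KS} and, for incident pairs,
from Cohen--Pohoata--Zakharov \cite{CPZ}. The theme of propagating a capacity across
scales is that of \cite{OAI}, and limiting entropies are used for another Fourier
problem in \cite{L6}; we need no result from these two preprints.

\subsection{Plan of the paper}
Section \ref{sec:prelim} collects the results that we quote. In \S\ref{sec:entropy} we
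construct the entropy function and prove local inequalities for it. They are combined
in \S\ref{sec:prop} to give Theorem \ref{thm:tri}. The results on the cubic moment are
deduced in \S\ref{sec:cubic}.

\medskip
\textbf{Notation.}
We write $e(x)=e^{2\pi ix}$, and $\|\xi\|$ for the distance from $\xi$ to $\Z$. We put
$[x]_s=N^{-s}\lfloor N^sx\rfloor$ for a number $x$, using the representative in $[0,1)$
if $x\in\R/\Z$. The symbol $X\lessapprox Y$ means $|X|\le T^{o(1)}Y$. A quantity is
negligible if it is $O_A(T^{-A})$ for all $A$. We always assume that $T$ is large.

\section{Preliminaries}\label{sec:prelim}

\subsection{Automorphic forms}
We have
\begin{equation}\label{eq:fourier}
 \phi(z)=\varrho\sqrt y\sum_{n\ne0}\lambda(n)\,e^{\pi T/2}K_{iT}(2\pi|n|y)\,e(nx),
\end{equation}
where $\lambda(n)=\pm\lambda(-n)$ are the Hecke eigenvalues and $\varrho\ll T^\eps$ by
\cite{HL}. Ki \cite[Theorem 1]{Ki} proved
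\begin{equation}\label{eq:Ki}
 \|\phi\|_4\ll T^\eps .
\end{equation}

\begin{lemma}\label{lem:six}
For $X\ge1$ we have $\sum_{1\le n\le X}|\lambda(n)|^6\ll X(TX)^\eps$.
\end{lemma}

\begin{proof}
The lift $\Sym^3\phi$ is cuspidal on $\mathrm{GL}(4)$ by \cite{KimShahidi}. By Brumley
\cite{Brumley}, $L(s)=L(s,\Sym^3\phi\times\Sym^3\phi)$ satisfies $L(s)\ll_{s,\eps}T^\eps$
for $s>1$. Let $\alpha_p^{\pm1}$ be the Satake parameters, with
$1\le|\alpha_p|\le p^{7/64}$ by \cite[Appendix 2]{Kim}. Either $|\alpha_p|=1$ and
$L_p(s)\ge1$, or $\alpha_p$ is real and $L_p(s)\ge(1-\alpha_p^6p^{-s})^{-1}$. Since
$|\lambda(p^k)|\le(k+1)|\alpha_p|^k$ and $(k+1)^6\le\binom{k+63}{63}$,
\[
 \sum_{n\ge1}\frac{|\lambda(n)|^6}{n^s}\le\prod_p(1-|\alpha_p|^6p^{-s})^{-64}
 \le(\zeta(s)L(s))^{64}.
\]
Take $s=1+\eps$.
\end{proof}

\subsection{Wave packets}
For $P=(w,\xi,\theta)$ let $\ell_P(v)=\xi+\theta(v-w)$.

\begin{lemma}\label{lem:inner}
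Let $\rho\le\rho'$ and $\theta-\theta'\ll(T\rho^2)^{-1}$. For any two fixed windows,
$\langle\varphi_{\rho,P},\varphi_{\rho',P'}\rangle$ vanishes unless $w-w'\ll\rho'$, and
\[
 \langle\varphi_{\rho,P},\varphi_{\rho',P'}\rangle\ll_A
 (\rho/\rho')^{1/2}\big(1+T\rho\|\xi-\ell_{P'}(w)\|\big)^{-A}.
\]
\end{lemma}

\begin{proof}
The summand is
$(\rho\rho')^{-1/2}T^{-1}g\big(\frac{n-Tw}{\rho T}\big)e((\xi-\ell_{P'}(w))n)$, where
$g$ has bounded support and bounded derivatives. Apply Poisson summation.
\end{proof}

Fix $\gamma_0$ supported in $[-1,1]$ with $\sum_{k\in\Z}\gamma_0(\cdot-k)^2=1$, and fix
$\rho$ and $\theta$. By Parseval's identity, the packets with window $\gamma_0$ and
\begin{equation}\label{eq:frame}
 w\in\rho\Z,\qquad\xi\in\lceil3\rho T\rceil^{-1}\Z/\Z
\end{equation}
form a tight frame: $a=C^{-1}\sum_P\langle a,\varphi_{\rho,P}\rangle\varphi_{\rho,P}$
with $C\asymp1$. The same holds for any nonzero window if $w$ runs over a coset of
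$T^{-1}\Z$ and $\xi$ is integrated over $\R/\Z$.

\subsection{The two-ends Furstenberg estimate}
We identify a line with the pair formed by its slope and intercept.

\begin{lemma}[Wang--Wu]\label{lem:WW}
Fix $0<\eps_2<\eps_1<1$. Let $\mathcal L$ be a bounded set of lines with at most
$Cr/\delta$ members in any ball of radius $r\in[\delta,1]$. Suppose that to each line
is assigned a set of at least $R$ grid squares of side $\delta$, lying in a bounded
region and within $O(\delta)$ of the line. Suppose also that no ball of radius
$\delta^{\eps_1}$ contains more than a proportion $\delta^{\eps_2}$ of such a set. Then
the number of squares in the union of these sets is
\[
 \gg_{\eps_1,\eps_2}\delta^{\eps_1}C^{-1}\delta^{1/2}R^{3/2}\,\#\mathcal L .
\]
\end{lemma}

\begin{proof}
For $C\ll1$ this is \cite[Theorem 1.5]{WW2} with $t=1$; see also
\cite[Theorem 2.1]{WW1}. In general, take a maximal subset with at most $r/\delta$
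members in each dyadic square of side $r=2^k\delta$. Every omitted line lies in a
square where equality holds, and the maximal such squares are disjoint. So the subset
has $\gg\#\mathcal L/C$ members.
\end{proof}

\subsection{Oscillatory integrals}
We use stationary phase in the following form \cite[Corollary 1.1.8]{Sogge}. Let
$\Theta(\eta,u)$ be smooth and real, and let $\eta_0\in\R^d$ be a nondegenerate
critical point of $\Theta(\cdot,u_0)$. If $b$ is smooth and supported close enough to
$(\eta_0,u_0)$, then
\begin{equation}\label{eq:sp}
 \int b(\eta,u)e(T\Theta(\eta,u))\dd\eta=T^{-d/2}A(u)\,e\big(T\Theta(\eta(u),u)\big).
\end{equation}
Here $\eta(u)$ is the critical point near $\eta_0$, and $A$ and its derivatives are
bounded uniformly in $T$.

\section{Entropy of wave packets}\label{sec:entropy}

We begin the proof of Theorem \ref{thm:tri}. With $D=\partial_2S-\partial_1S$, we have
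on $\cM$
\begin{equation}\label{eq:D}
 \xi_1-\xi_2=D(w_1,w_2),\qquad\theta_1=\partial_1D,\qquad\theta_2=-\partial_2D,\qquad
 \partial_1\partial_2D\ne0 .
\end{equation}
We may take $K$ to be a small disc, so that each map $w\mapsto(w_j,\theta_j(w))$ is
bi-Lipschitz near $K$. After a dyadic decomposition of $|a_j|$, we may assume
$|a_j|\le1_{E_j}$ with $1\le\#E_j\ll T$, and it suffices to prove
\begin{equation}\label{eq:goal}
 \mathcal I\lessapprox\prod_j(\#E_j/T)^{1/6}.
\end{equation}
We take any sequence of such data with $T\to\infty$ and $\mathcal I\ge T^{-1/2}$, and
prove \eqref{eq:goal} along a subsequence.

Fix $\Lambda=T^{o(1)}$ so large that the inner product in Lemma \ref{lem:inner} is
$O(T^{-100})$ whenever $T\rho\|\xi-\ell_{P'}(w)\|\ge\Lambda-1$. The construction below
is first made for a fixed integer $J$. By a diagonal argument we then let $J\to\infty$
so slowly that the errors $o(1)$ stay $o(1)$ after summation over $J$ steps.

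\subsection{Chains of packets}
For $0\le i\le J$ put
\[
 t_i=i/J,\qquad s_i=(3-t_i)/2,\qquad\rho_i=N^{-s_i},\qquad\Delta=1/(2J).
\]
Then $T\rho_i^2=N^{t_i}$ and $T\rho_i=N^{s_i+t_i}$. A packet of \emph{level} $i$ is a
member of the frame \eqref{eq:frame} of width $\rho_i$, with slope in $N^{-t_i}\Z$. Let
$c_j(P)$ be its inner product with $a_j$.

Call a triple $(P^1,P^2,P^3)$ of level $J$ \emph{admissible} if there is
$(w,\xi)\in\cM$ such that each $P^j$ has centre $w_j+O(1/N)$ and slope
$[\theta_j(w)]_1$, and $\|\ell_{P^j}(w_j)-\xi_j\|\le\Lambda N^{-2}$. One member of the
triple determines $w$ up to $O(1/N)$. By \eqref{eq:D} and Taylor's formula,
\begin{equation}\label{eq:top}
 \|\ell_{P^1}(x)-\ell_{P^2}(y)-D(x,y)\|\lessapprox N^{-2}
 \quad\text{for }(x,y)=(w_1,w_2)+O(1/N),
\end{equation}
and likewise for the other pairs. So each packet lies in $\lessapprox1$ admissible
triples, and each triple arises from a subset of $\cM$ of measure $\lessapprox N^{-4}$.
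Expand the $a_j$ in the frames of level $J$ and apply Lemma \ref{lem:inner}. By
pigeonholing, there is a set $\mathcal X$ of admissible triples, on which each
$|c_j(P^j)|$ is at least $T^{-2}$ and constant up to a factor $2$, such that
\begin{equation}\label{eq:X}
 \mathcal I\lessapprox N^{-4}\,\#\mathcal X\prod_j|c_j(P^j)| .
\end{equation}

Fix $j$ and drop it from the notation. Let $P'=(w',\xi',\theta')$ have level $i+1$. Its
\emph{block} is the set of $P=(w,\xi,\theta)$ of level $i$ with
\begin{equation}\label{eq:block}
 \theta=[\theta']_{t_i},\quad|w-w'|\le2\rho_{i+1},\quad
 \big\|\xi-[\xi']_{s_i+t_i}-\theta'(w-w')\big\|\le\Lambda N^{-s_i-t_i}.
\end{equation}
A block has $\lessapprox N^\Delta$ members. For a given $\theta'$, each $P$ lies in
$\lessapprox1$ different blocks. By the frame expansion and Lemma \ref{lem:inner},
\[
 c(P')=\sum_{P\text{ in the block}}k(P',P)c(P)+O(T^{-50}).
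\]
For fixed slopes, the full matrix $k$ has entries $\ll N^{-\Delta/2}$ and $\ell^2$
operator norm $\ll1$. Split the block according to the dyadic size of $|c(P)|$. If
$|c(P')|\ge T^{-3}$, one of the parts contributes $\gg|c(P')|/\log T$ to the sum. Select
such a part and call it $\mathcal C(P')$. If $|c|\asymp\alpha$ on a part $\mathcal C$,
then
\begin{equation}\label{eq:step}
 |c(P')|\lessapprox N^{-\Delta/2}\alpha\,\#\mathcal C,\qquad
 \sum_{P'}|c(P')|^2\lessapprox\alpha^2\,\#\mathcal C,
\end{equation}
where $P'$ runs over the packets with a given slope and with $\mathcal C(P')=\mathcal C$.

Now choose $(P_J^1,P_J^2,P_J^3)$ uniformly at random from $\mathcal X$. For
$i=J-1,\dots,0$, and independently for each $j$, choose $P_i^j$ uniformly from
$\mathcal C(P_{i+1}^j)$. By \eqref{eq:step}, all the coefficients met in this way exceed
$T^{-3}$, so the three chains are well defined.

\subsection{The random incidence}
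Let $x$ and $y$ be the centres of $P_0^1$ and $P_0^2$, and put $\xi=\ell_{P_J^1}(x)$,
$\zeta=\ell_{P_J^2}(y)$. The function
\[
 \sigma(t)=\min\big((3-t)/2,\ 3-2t\big)
\]
is a decreasing involution of $[0,3/2]$ with $\sigma(t_i)=s_i$. The region
\[
 \Omega=\{(s,t):0\le t\le3/2,\ 0\le s\le\sigma(t)\}
\]
is symmetric, and $s+t\le2$ on it. For $(s,t)\in\Omega$ define
\[
 Q(s,t)=\big([x]_s,\ [y]_t,\ [\xi-D(x,[y]_t)]_{s+t}\big).
\]
We say that one random variable \emph{determines} another if each value of the first is
compatible with $\lessapprox1$ values of the second. Two variables are
\emph{equivalent} if they determine each other.

\begin{lemma}\label{lem:Q}
Let $(s,t),(s',t')\in\Omega$.
\begin{itemize}
\item[(i)] If $s'+t'\le s+t$, then $(Q(s,t),[x]_{s'},[y]_{t'})$ determines $Q(s',t')$.
In general, each value of $Q(s,t)$ is compatible with $O(N^{2|s-s'|+2|t-t'|})$ values of
$Q(s',t')$.
\item[(ii)] $Q(s,t)$ is equivalent to $([x]_s,[y]_t,[\zeta+D([x]_s,y)]_{s+t})$.
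\item[(iii)] $P_i^1$ is equivalent to $Q(s_i,t_i)$, and $P_i^2$ to $Q(t_i,s_i)$.
\end{itemize}
\end{lemma}

\begin{proof}
The function $D(\cdot,[y]_t)-D(\cdot,[y]_{t'})$ has derivative $O(N^{-\min(t,t')})$, and
$\max(s,s')+\min(t,t')\ge\min(s+t,s'+t')$. This gives (i). Part (ii) follows from
\eqref{eq:top} and
\[
 D(x,y)-D(x,[y]_t)-D([x]_s,y)+D([x]_s,[y]_t)\ll N^{-s-t}.
\]
For (iii), let $P_i^1$ have centre $w$ and slope $\theta$. Summing \eqref{eq:block} along
the chain gives
\[
 x-w\lessapprox N^{-s_i},\qquad\theta-\partial_1D(x,y)\lessapprox N^{-t_i},\qquad
 \|\ell_{P_i^1}(x)-\xi\|\lessapprox N^{-s_i-t_i}.
\]
Since $s_i\ge t_i$ and $\partial_1\partial_2D\ne0$, the pair $(w,\theta)$ is equivalent
to $([x]_{s_i},[y]_{t_i})$. Also $\ell_{P_i^1}-D(\cdot,[y]_{t_i})$ has derivative
$\lessapprox N^{-t_i}$ between $w$ and $x$. So, given this pair, the frequency of
$P_i^1$ is equivalent to the last entry of $Q(s_i,t_i)$. The claim for $P_i^2$ follows
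in the same way from (ii).
\end{proof}

By (ii), every statement below has a \emph{mirror image}, in which the two chains are
exchanged.

\subsection{Uniformization}
Form a list of all the $P_i^j$ and their slopes, and of the variables $[x]_s$, $[y]_t$,
$Q(s,t)$ with $s,t\in\Delta\Z$, defined for each of the three pairs of chains. Every
outcome has probability at least $T^{-O_J(1)}$. So there is an event of probability at
least $(\log T)^{-O_J(1)}$ on which the following are constant up to a factor $2$: the
probability of the value taken by each tuple from the list, and the quantities
\[
 |c_j(P_i^j)|^2\asymp N^{3-b_i^j},\qquad\#\mathcal C(P_{i+1}^j)\asymp N^{m_i^j}.
\]
We condition on this event, and let $H$ denote Shannon entropy to base $N$.

Each tuple $Z$ now takes at most $N^{H(Z)+o(1)}$ values, each with probability at most
$N^{-H(Z)+o(1)}$. With probability $1-o(1)$ the outcome is \emph{typical}, meaning that
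the value of every $Z$ has probability $N^{-H(Z)+o(1)}$. The values of $Z$ had
probability $N^{-H(Z)+o(1)}$ before conditioning as well. Hence multiplicative
identities between the original probabilities become additive identities between
entropies, up to $o(1)$. In particular the Markov property of the chains persists in
this sense, and
\begin{equation}\label{eq:markov}
 H(P_i^j\mid P_{i+1}^j)=m_i^j+o(1),
\end{equation}
also when we condition further on the other chains. Parameters outside $\Delta\Z$ are
handled by rounding, at a cost of $O(1/J)=o(1)$ in the exponents.

Put $h=\log_N\#\mathcal X$, so that $H(P_J^j)=h+o(1)$ for each $j$. Drop $j$ again, and
let $r_i$ be the entropy of the slope of $P_{i+1}$ given $P_i$. Given $P_i$ and this
slope, the second bound in \eqref{eq:step} leaves $\lessapprox N^{m_i+b_{i+1}-b_i}$
choices for $P_{i+1}$. We compute $H(P_i,P_{i+1})$ in two ways, using
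\eqref{eq:markov}, and get
\[
 b_{i+1}-b_i\ge d_i-o(1),\qquad\text{where }d_i=H(P_{i+1})-H(P_i)-r_i\ge-m_i-o(1).
\]
The first bound in \eqref{eq:step} gives $b_{i+1}-b_i\ge\Delta-2m_i-o(1)$. Set
$\varpi_i=\max(0,\Delta-2m_i-d_i)$. Then $r_i,m_i,\varpi_i\ll\Delta$ and
\begin{equation}\label{eq:disp}
 H(P_{i+1})-H(P_i)+\varpi_i\ge r_i+\Delta-2m_i .
\end{equation}
Moreover $b_{i+1}-b_i\ge d_i+\varpi_i-o(1)$. With $r^j=\sum_ir_i^j$,
$\varpi^j=\sum_i\varpi_i^j$ and $\kappa_j=b_0^j-H(P_0^j)$, summation gives
$b_J^j\ge h-r^j+\varpi^j+\kappa_j-o(1)$. So \eqref{eq:X} yields
\begin{equation}\label{eq:I}
 2\log_N\mathcal I\le1-h+\sum_j(r^j-\varpi^j-\kappa_j)+o(1).
\end{equation}

Only $O(1)$ slopes occur at level $0$. For each of them, $\sum|c_j(P)|^2\ll\#E_j$. The
same sum over the packets centred in an interval of length $N^{-s}\ge\rho_0$ is
$\ll N^{3-s}$, since $|a_j|\le1$. Therefore
\begin{equation}\label{eq:kappa}
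 N^{-\kappa_j}\lessapprox\#E_j/T,\qquad H([x]_s)\ge s-\kappa_1-o(1)\quad(0\le s\le3/2).
\end{equation}
We relabel so that $r^3\le\min(r^1,r^2)$.

\subsection{The limiting functions}
Define nondecreasing, piecewise linear functions $p,q$ on $[0,3/2]$ and $\varpi$ on
$[0,2]$, all vanishing at $0$, as follows. The function $p$ increases by $r_i^1$ on
$[t_i,t_{i+1}]$ and by $m_i^2$ on $[s_{i+1},s_i]$. The function $q$ is its mirror image.
The function $\varpi$ vanishes on $[0,3/2]$ and increases by $\varpi_i^1+\varpi_i^2$ on
$[s_i+t_i,s_{i+1}+t_{i+1}]$.

These functions are uniformly Lipschitz. By Lemma \ref{lem:Q}(i), so is $H(Q(s,t))$, up
to $o(1)$. Along a subsequence they all converge uniformly, and the numbers $h$, $r^j$,
$\varpi^j$, $\kappa_j$ converge. We keep the same letters for the limits, and put
\[
 \cH(s,t)=\lim H(Q(s,t)),\qquad G(s,t)=\cH(s,t)+\varpi(s+t).
\]
Then $G$ is Lipschitz and nondecreasing in each variable, $\kappa_j\ge0$, and
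\begin{equation}\label{eq:data}
 G(s,0)\ge s-\kappa_1,\quad G(1,1)=h+\varpi^1+\varpi^2,\quad p(1)=r^1,\quad q(1)=r^2 .
\end{equation}
By \eqref{eq:disp} and Lemma \ref{lem:Q}(iii), for $0\le t\le t'\le1$,
\begin{equation}\label{eq:bdry}
 G(\sigma(t'),t')-G(\sigma(t),t)\ge p(t')-p(t)+\frac{t'-t}2
 -2\big(q(\sigma(t))-q(\sigma(t'))\big).
\end{equation}

\begin{lemma}\label{lem:branch}
For $(s,t)\in\Omega$ and $t\le t'\le3/2$,
\[
 H([y]_{t'}\mid Q(s,t))\ge p(t')-p(t)-o(1).
\]
\end{lemma}

\begin{proof}
Round $t,t'$ down to the grid formed by the $t_i$ and the $s_i$, and apply the chain
rule along this grid. First consider a step $[t_i,t_{i+1}]$, so that $t=t_k$ with
$k\le i$. The pair $(P_k^1,P_i^1)$ determines $Q(s,t)$ and $[y]_{t_i}$. Together with
$[y]_{t_{i+1}}$ it determines the slope of $P_{i+1}^1$. By the Markov property, the step
contributes at least $r_i^1-o(1)$.

Next consider a step $[s_{i+1},s_i]$. The first chain and $P_{i+1}^2$ determine $Q(s,t)$
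and $[y]_{s_{i+1}}$. Together with $[y]_{s_i}$ they determine $P_i^2$, by
\eqref{eq:block}. By \eqref{eq:markov}, the step contributes at least $m_i^2-o(1)$.
\end{proof}

\subsection{Two incidence inequalities}
Call $t<3/2$ \emph{active} if $p(t')>p(t)$ for all $t'>t$.

\begin{lemma}\label{lem:furst}
Let $t$ be active, $0<\tau\le\min(s,t)$, and $(s+\tau,t),(s,t+\tau)\in\Omega$. Put
$c=\min_{s\le v\le s+\tau}(G(v,t)-v)$. Then
\begin{align}
 G(s,t+\tau)-s&\ge c+\tfrac12\tau+\tfrac32\big(p(t+\tau)-p(t)\big),\label{eq:Fa}\\
 G(s+\tau,t)-s&\ge c+\tfrac12\tau+\tfrac12\big(p(t+\tau)-p(t)\big)+q(s+\tau)-q(s).
 \label{eq:Fb}
\end{align}
\end{lemma}

\begin{proof}
Let $\delta=N^{-\tau}$ and $\beta=H([y]_{t+\tau}\mid Q(s+\tau,t))$. Fix a value
$(x_0,y_0,\xi_0)$ of $Q(s,t)$ at least half of whose probability comes from typical
outcomes. On it, put
\[
 X=N^s(x-x_0),\qquad Y=N^t(y-y_0),\qquad W=N^{s+t}\big(\xi-D(x,y_0)-\xi_0\big),
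\]
all in $[0,1]$. Up to a bounded ambiguity, $Q(v,t)$ records $(X,W)$ to precision
$N^{s-v}$, for $s\le v\le s+\tau$. Likewise $Q(s,t+\tau)$ records the point
$(Y,W-c_0XY)$ to precision $\delta$, where $c_0=\partial_1\partial_2D(x_0,y_0)$. Here we
used Taylor's formula, whose error is $O(N^{-s}+N^{-t})=O(\delta)$.

Consider the values of $Q(s+\tau,t)$ for which at least a quarter of the conditional
probability is typical. With each we associate the line with slope $-c_0X$ and intercept
$W$. There are at least $N^{\cH(s+\tau,t)-\cH(s,t)-o(1)}$ such lines, and at most
$N^{\cH(s+\tau,t)-\cH(v,t)+o(1)}$ of them lie in a ball of radius $N^{s-v}$. Since
$\varpi$ is nondecreasing, the first hypothesis of Lemma \ref{lem:WW} holds with
\[
 \log_NC=G(s+\tau,t)-s-\tau-c+o(1).
\]

Assign to each line the $\delta$-squares containing the points $(Y,W-c_0XY)$ of its
typical outcomes. There are at least $N^{\beta-o(1)}$ of them. Fix $\eps_1\in(0,1)$. By
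Lemma \ref{lem:branch}, a ball of radius $\delta^{\eps_1}$ contains at most
$N^{\beta-p(t+\eps_1\tau)+p(t)+o(1)}$ of them. As $t$ is active, the last hypothesis of
Lemma \ref{lem:WW} holds for some $\eps_2>0$. The total number of squares is at most
$N^{\cH(s,t+\tau)-\cH(s,t)+o(1)}$. We apply the lemma and let $\eps_1\to0$. Since
$G-\cH$ takes the same value at $(s,t+\tau)$ and $(s+\tau,t)$, the result is
\[
 G(s,t+\tau)-s\ge c+\tfrac12\tau+\tfrac32\beta-o(1).
\]
By Lemma \ref{lem:branch}, $\beta\ge p(t+\tau)-p(t)-o(1)$, and \eqref{eq:Fa} follows. By
Lemma \ref{lem:Q}(i) and the mirror image of Lemma \ref{lem:branch},
\[
 G(s+\tau,t)+\beta\ge G(s,t+\tau)+q(s+\tau)-q(s)-o(1),
\]
and this gives \eqref{eq:Fb}.
\end{proof}

\begin{lemma}\label{lem:two}
Let $t$ be active, $s\le s'\le\sigma(t)$, $(s,t^+)\in\Omega$ and $t^+\ge t+s'-s$. Then
\[
 H([x]_{s'}\mid Q(s,t^+))\le\tfrac12\big(G(s',t)-G(s,t)\big)+o(1).
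\]
\end{lemma}

\begin{proof}
We may assume $s'>s$ and $t^+=t+s'-s$. Let $B=Q(s,t)$ and $Z=(B,Q(s',t))$. Take two
outcomes that share the value of $Z$ and are conditionally independent given it. Let
$L_1,L_2$ be their values of $Q(s,t^+)$, and $y_1,y_2$ their values of $[y]_{t^+}$. Fix
$0<\eps<s'-s$. As $t$ is active, Lemma \ref{lem:branch} and the uniformization show that
$|y_1-y_2|\ge N^{-t-\eps}$ with probability $1-o(1)$.

Since the outcomes share $Q(s',t)$, the last entries of $L_1$ and $L_2$ differ by
$D(x,y_2)-D(x,y_1)+O(N^{-s'-t})$ modulo $1$, where $x$ belongs to either outcome. The
derivative of this expression in $x$ has size $\asymp|y_1-y_2|$. So when $y_1,y_2$ are
separated as above, $L_1,L_2$ leave $O(N^\eps)$ values for $[x]_{s'}$. Hence
$H(Z\mid L_1,L_2)\le\eps+o(1)$. Conditional independence gives
$I(Z;L_1,L_2\mid B)\le2I(Z;L_1\mid B)$ for the mutual information, so
\[
 H(Z\mid B)-\eps-o(1)\le2H(Z\mid B)-2H(Z\mid L_1,B).
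\]
Finally, $L_1$ determines $B$, and $H(Z\mid B)\le G(s',t)-G(s,t)+o(1)$. Let $\eps\to0$.
\end{proof}

\section{Propagation of entropy}\label{sec:prop}

Put
\[
 V(s,t)=G(s,t)-s-t,\qquad\tilde p(t)=\tfrac32p(t)-\tfrac12t,\qquad
 \tilde q(s)=\tfrac32q(s)-\tfrac12s .
\]

\subsection{Propagation in one variable}
In this section $s_1,t_0,t_1$ are arbitrary parameters, not grid points.

\begin{lemma}\label{lem:prop}
If $(s_1,t_1)\in\Omega$ and $0\le t_0\le t_1$, then
\[
 V(s_1,t_1)\ge\min_{s_1\le s\le\sigma(t_0)}V(s,t_0)
 +\tilde p(t_1)+\min_{[t_0,t_1]}\tilde p-2\tilde p(t_0).
\]
\end{lemma}

\begin{proof}
We may assume $t_0<t_1$ and, by continuity, $s_1>0$. Let $z_1=s_1+t_1$ and
\[
 c(t)=\min\{G(s,t)-s:\ s_1\le s\le\min(\sigma(t),z_1-t)\},\qquad t_0\le t\le t_1 .
\]
This function is Lipschitz and nondecreasing. We shall use that $\sigma(t)+t$ increases
on $[0,1]$ and decreases on $[1,3/2]$.

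\emph{Step 1. For almost every $t$ with $p'(t)>0$ we have $c'(t)\ge\frac12+\frac32p'(t)$.}
Such a $t$ is active. Let $b(t)=G(\sigma(t),t)-\sigma(t)$. We may assume that
$t_0<t<t_1$, that $b$ and $c$ are differentiable at $t$, and that $\sigma(t)+t\ne z_1$.

Suppose that $\sigma(t)+t>z_1$ or $b(t)>c(t)$. Then for small $\tau$, a point $s$
attaining $c(t+\tau)$ satisfies $s+\tau\le\min(\sigma(t),z_1-t)$. The claim follows from
\eqref{eq:Fa}.

Otherwise $\sigma(t)+t<z_1$ and $b(t)=c(t)$. Then $t<1$ and $b\ge c$ near $t$, so
$b'(t)=c'(t)$. Inequality \eqref{eq:Fb} with $s=\sigma(t)-\tau$ becomes
\[
 2\big(q(\sigma(t))-q(\sigma(t)-\tau)\big)\le\tau-p(t+\tau)+p(t).
\]
Insert this in \eqref{eq:bdry} with $t'=t+2\tau$. We get
$b(t+2\tau)-b(t)\ge(1+3p'(t))\tau-o(\tau)$, which proves the claim.

\emph{Step 2. If $t$ is active and $t_0\le t<t^+\le t_1$, then
$c(t^+)\ge c(t)+\frac12(t^+-t)$.}
Let $s$ attain $c(t^+)$, and put $z=s+t^+$. If $z\le\sigma(t)+t$, let $(s',t')=(z-t,t)$.
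Otherwise $t<1$, and we let $(s',t')=(3-z,2z-3)$, so that $t'\le1$ and $s'=\sigma(t')$.
In both cases $s'+t'=z$, $t\le t'\le t^+$ and $s\le s'\le\min(\sigma(t),z_1-t)$. We have
\begin{equation}\label{eq:half}
 G(s',t')\ge G(s',t)+\tfrac12(t'-t).
\end{equation}
This is trivial in the first case. In the second case, apply Lemma \ref{lem:two} and the
mirror image of Lemma \ref{lem:branch} to $H([x]_{\sigma(t)}\mid Q(s',t'))$. They give
$2(q(\sigma(t))-q(s'))\le G(\sigma(t),t)-G(s',t)$, and then \eqref{eq:half} follows from
\eqref{eq:bdry}.

Next, $Q(s,t^+)$ and $[x]_{s'}$ determine $Q(s',t')$. So Lemma \ref{lem:two} gives
$G(s',t')-G(s,t^+)\le\frac12(G(s',t)-G(s,t))$. With \eqref{eq:half} we obtain
\[
 G(s,t^+)\ge\tfrac12\big(G(s,t)+G(s',t)+t'-t\big)\ge c(t)+s+\tfrac12(t^+-t).
\]

\emph{Step 3.} Let $\tau_0$ be the last point of $[t_0,t_1]$ with $p(\tau_0)=p(t_0)$. For
$\eps>0$, let $\mathcal E$ be the set of $t\in[\tau_0,t_1]$ such that
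$p(t')-p(t)\ge\eps(t'-t)$ for all $t'\in[t,t_1]$. This set is closed and contains $t_1$.
Its least element $\tau_\eps$ minimizes $p(t)-\eps t$ on $[\tau_0,t_1]$, so
$\tau_\eps\to\tau_0$ as $\eps\to0$. At almost every point of $\mathcal E$ we have
$p'\ge\eps$, and Step 1 applies. If $(t,t^+)$ is a component of
$[\tau_\eps,t_1]\setminus\mathcal E$, then $t$ is active and $p(t^+)-p(t)=\eps(t^+-t)$,
and Step 2 applies. Adding these contributions and letting $\eps\to0$, we find
\[
 c(t_1)-c(t_0)\ge\tfrac12(t_1-\tau_0)+\tfrac32\big(p(t_1)-p(t_0)\big).
\]
The right side equals $t_1-t_0+\tilde p(t_1)+\tilde p(\tau_0)-2\tilde p(t_0)$. Since
$c(t_1)=V(s_1,t_1)+t_1$, the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:tri}}
For $(u,t)\in[0,1]^2$ let
\[
 A(u,t)=\min_{u\le s\le\sigma(t)}V(s,t),\qquad
 B(u,t)=\min_{t\le t'\le\sigma(u)}V(u,t').
\]
Call $(u,t)$ \emph{good} if
\[
 \tilde q(u)=\min_{[u,1]}\tilde q,\quad\tilde p(t)=\min_{[t,1]}\tilde p,\quad
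 A(u,t)\ge2\tilde p(t)-\kappa_1,\quad B(u,t)\ge2\tilde q(u)-\kappa_2 .
\]
If $u$ and $t$ minimize $\tilde q$ and $\tilde p$ on $[0,1]$, then $(u,t)$ is good. This
follows from \eqref{eq:data}, Lemma \ref{lem:prop} with $t_0=0$, and their mirror images.
The good pairs form a compact set. Choose one that maximizes $\tilde q(u)+\tilde p(t)$.

Suppose that for some $\eps>0$ we have both $\tilde q>\tilde q(u)+\eps$ on
$[1,\sigma(t)]$ and $\tilde p>\tilde p(t)+\eps$ on $[1,\sigma(u)]$. Let $u'$ be the last
point of $[u,1]$ with $\tilde q(u')=\tilde q(u)+\eps$, and define $t'$ similarly. Lemma
\ref{lem:prop} gives $B(u,t')\ge A(u,t)+\eps$. Its mirror image gives
$A(u',t')\ge B(u,t')+\eps$. Hence $A(u',t')\ge2\tilde p(t')-\kappa_1$, and by symmetry
$B(u',t')\ge2\tilde q(u')-\kappa_2$. So $(u',t')$ is good, which contradicts maximality.

After exchanging the chains if necessary, we may therefore assume that a minimum point
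$s^*$ of $\tilde q$ on $[1,\sigma(t)]$ has $\tilde q(s^*)\le\tilde q(u)$. Then $s^*$
minimizes $\tilde q$ on $[u,\sigma(t)]$, and the mirror image of Lemma \ref{lem:prop}
gives
\[
 A(u,t)\ge B(u,t)+2\tilde q(s^*)-2\tilde q(u)\ge2\tilde q(s^*)-\kappa_2 .
\]
Average this with $A(u,t)\ge2\tilde p(t)-\kappa_1$, using the weights $2/3$ and $1/3$.
Put $t^*=3-2s^*\in[t,1]$, so that $\tilde p(t^*)\ge\tilde p(t)$. By Lemma \ref{lem:prop},
\[
 V(s^*,t^*)\ge A(u,t)+\tilde p(t^*)-\tilde p(t)
 \ge\tfrac23\tilde p(t^*)+\tfrac43\tilde q(s^*)-\tfrac13\kappa_1-\tfrac23\kappa_2 .
\]
Inequality \eqref{eq:bdry} between $t^*$ and $1$ can be rewritten as
\[
 V(1,1)-V(s^*,t^*)\ge\tfrac23\big(\tilde p(1)-\tilde p(t^*)\big)
 +\tfrac43\big(\tilde q(1)-\tilde q(s^*)\big).
\]
We add the last two inequalities and use \eqref{eq:data}. Since $r^3\le r^2$,
\[
 h+\varpi^1+\varpi^2\ge1+r^1+2r^2-\tfrac13\kappa_1-\tfrac23\kappa_2
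 \ge1+\sum_jr^j-\tfrac23\sum_j\kappa_j .
\]
Now \eqref{eq:I} gives $\log_N\mathcal I\le-\frac16\sum_j\kappa_j+o(1)$. By
\eqref{eq:kappa} this implies \eqref{eq:goal}, and Theorem \ref{thm:tri} is proved. \qed

\section{The cubic moment}\label{sec:cubic}

In this section $z=x+iy$ is again a point of $\mathbb H$. We first prove a bound for
arbitrary coefficients.

\begin{proposition}\label{prop:local}
Let $\eps>0$ be small and $N\le U\le T^{1-4\eps}$. Let $\Psi$ be smooth on
$\R/\Z\times\R$ and supported in $1/5\le y\le2$, with
$\partial^\alpha\Psi\ll_\alpha U^{|\alpha|}$ for all $\alpha$. If
\[
 F(z)=\sum_{0<|n|\le3T}a(n)\,e^{\pi T/2}K_{iT}(2\pi|n|y)\,e(nx),
\]
then
\[
 \iint\Psi F^3\dd x\dd y\ll T^{O(\eps)}(U/T)^{1/2}\|a\|_6^3 .
\]
\end{proposition}

In the proof we normalize $\|a\|_6=1$ and put
\[
 \delta=T^{\eps-1}U\ge N^{-2},\qquad\rho=\max(\delta,1/N).
\]
The Fourier transform of $\Psi$ is negligible at frequencies larger than $\delta T$.

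\subsection{Integral transforms}
By \cite[10.32.7]{DLMF},
\[
 e^{\pi T/2}K_{iT}(X)=\frac12\int_\R e^{i(X\sinh\tau-T\tau)}\dd\tau .
\]
Take $X=2\pi|n|y$, and put $u=n/T$, $\eta=|u|\sinh\tau$ and $v=(u,\eta)$. The phase has
derivative $T(2\pi y|v|-1)$, and its higher derivatives are $\ll T|v|$. So with
negligible error we may insert a fixed smooth cutoff to $|v|\asymp1$. Split the integral
smoothly into two parts, supported where $\pm\tau\ge-1$, and write
$\tau=\pm\log((|v|\pm\eta)/|u|)$. Up to a negligible error,
\[
 e^{\pi T/2}K_{iT}(2\pi|n|y)=\sum_\pm|u|^{\pm iT}
 \int b_\pm(v)\,e\big(T(\eta y-g_\pm(v))\big)\dd\eta,
\]
where $g_\pm(v)=\pm\frac1{2\pi}\log(|v|\pm\eta)$, and $b_\pm\in C_c^\infty(\R^2)$ is a
fixed function supported where $|v|\pm\eta>0$. We have
\begin{equation}\label{eq:g}
 2\pi\partial_\eta g_\pm=\frac1{|v|},\qquad
 2\pi\partial_\eta^2g_\pm=-\frac\eta{|v|^3},\qquad
 2\pi\partial_ug_\pm=\pm\frac1u-\frac\eta{u|v|}.
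\end{equation}

Absorb $|u|^{\pm iT}$ into $a(n)$, and apply a fixed fine partition of unity to $b_\pm$.
It then suffices to bound $\mathcal T(a_1,a_2,a_3)$, where $|a_j|=|a|$ and
\begin{gather*}
 \mathcal T(f_1,f_2,f_3)=\iint\Psi\prod_j\mathcal K_jf_j\dd x\dd y,\qquad
 \mathcal K_jf(z)=\sum_nf(n)k_j(n/T,y)e(nx),\\
 k_j(u,y)=\int b_j(v)\,e\big(T(\eta y-g_j(v))\big)\dd\eta .
\end{gather*}
Here $g_j\in\{g_+,g_-\}$, and $b_j$ has small support. If $v_1+v_2+v_3\ne0$ on the
supports, then $\mathcal T$ is negligible. If $|v_1|=|v_2|=|v_3|$ never holds there, then
for each $y$ one of the $k_j$ is negligible, by \eqref{eq:g}. By compactness, we may
therefore assume that the supports lie as close as we like to three vectors of equal
length with sum zero. We label these so that $\eta_3\ne0$.

\begin{lemma}\label{lem:kernel}
For $u=(u_1,u_2,u_3)$ we have
\begin{equation}\label{eq:kernel}
 \prod_jk_j(u_j,y)=\frac1T\int A(u,\nu)\,e\big(T(\nu y+S(u,\nu))\big)\dd\nu .
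\end{equation}
Here $A$ has small support and bounded derivatives, $S$ is a fixed smooth function near
this support, and the restriction of $S(\cdot,0)$ to $\Pi$ satisfies \eqref{eq:nondeg}.
\end{lemma}

\begin{proof}
Fix $\nu=\eta_1+\eta_2+\eta_3$. The phase $-\sum g_j(v_j)$ is stationary when all the
$|v_j|$ have the same value $|v|$. By \eqref{eq:g}, its Hessian determinant is then a
nonzero multiple of $\eta_1\eta_2+\eta_2\eta_3+\eta_3\eta_1$. At $\nu=0$ this equals
$-\frac12\sum\eta_j^2\ne0$. So \eqref{eq:sp} gives \eqref{eq:kernel}, with $S$ the
critical value.

Let $u\in\Pi$ and $\nu=0$. The $v_j$ then meet at angles $2\pi/3$, so
\[
 u_1\eta_2-u_2\eta_1=\pm\tfrac{\sqrt3}2|v|^2,\qquad
 R:=u_1^2+u_1u_2+u_2^2=\tfrac34|v|^2 .
\]
We have $D=\partial_2S-\partial_1S=\partial_ug_1(v_1)-\partial_ug_2(v_2)$. By
\eqref{eq:g}, for $u_1u_2\ne0$ the function $2\pi D$ equals $\pm\sqrt R/(u_1u_2)$ plus
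functions of one variable. Since
\[
 \partial_1\partial_2\frac{\sqrt R}{u_1u_2}=-\frac34R^{-3/2},
\]
we get $|\partial_1\partial_2D|=3/(8\pi R^{3/2})$. By continuity this also holds where
$u_1u_2=0$.
\end{proof}

\begin{lemma}\label{lem:block}
Let $w\in\Pi$, and let $f_j$ be supported where $n/T-w_j\ll\rho$. Then
\[
 \mathcal T(f_1,f_2,f_3)\ll\rho^{1/2}\|f_1\|_2\|f_2\|_2\|f_3\|_2 .
\]
\end{lemma}

\begin{proof}
We may assume that $(w,0)$ is close to the support of $A$. Let $y_0=-\partial_\nu S(w,0)$.
Split $\Psi$ smoothly, on the scale $\rho$, into parts supported where $|y-y_0|\le2C\rho$
and $|y-y_0|\ge C\rho$, with $C$ a large constant. As $1/\rho\le U$, both parts satisfy
the same derivative bounds as $\Psi$. For the second part we may therefore restrict
\eqref{eq:kernel} smoothly to $|\nu|\le2\rho$. Then $|y+\partial_\nu S|\ge\rho$. Since
$T\rho^2\ge N$, integration by parts in $\nu$ shows that this part is negligible.

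Since $\eta_3\ne0$, the second derivative test gives $k_3\ll T^{-1/2}$. So
$\int_0^1|\mathcal K_3f_3|^2\dd x\ll\|f_3\|_2^2$ for each $y$. By the Cauchy--Schwarz
inequality, it remains to prove
\begin{equation}\label{eq:bil}
 \int_\R\int_0^1|\mathcal K_1f_1\,\mathcal K_2f_2|^2\dd x\dd y\ll\|f_1\|_2^2\|f_2\|_2^2 .
\end{equation}
In the product $k_1k_2$ fix $\nu=\eta_1+\eta_2$, which is bounded away from $0$. The
critical point is given by $|v_1|=|v_2|$, and it is nondegenerate by \eqref{eq:g}. By
\eqref{eq:sp} and Plancherel's theorem, the left side of \eqref{eq:bil} equals
\[
 \frac1{T^2}\sum_m\int\Big|\sum_{n_1+n_2=m}f_1(n_1)f_2(n_2)A_1(u_1,u_2,\nu)\,
 e\big(TS_1(u_1,u_2,\nu)\big)\Big|^2\dd\nu,
\]
where $u_j=n_j/T$ and $\partial_\nu S_1=-1/(2\pi|v_1|)$. For fixed $m$ and $\nu$, the
point $v_1$ lies on the perpendicular bisector of the segment from $0$ to $(m/T,\nu)$.
This line is parametrized by $u_1$, because $\nu\ne0$. Along it $|v_1|$ has nonzero
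derivative, because $v_1\ne v_2$. So after opening the square, integration by parts
bounds the $\nu$-integral for the pair $n_1,n_1'$ by $O((1+|n_1-n_1'|)^{-2})$. This gives
\eqref{eq:bil}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:local}}
Define $\theta_j$ and $\cM$ from $S(\cdot,0)|_\Pi$, with $K$ a fixed compact neighbourhood
of the relevant part of the support of $A$. Take windows $\gamma_1=\gamma_2$ supported in
$[-1,1]$ with $\int\gamma_1^2=1$, and $\gamma_3$ equal to $1$ on $[-3,3]$. Whenever
$|u_1+u_2+u_3|\le\rho$,
\[
 \rho^{-2}\int_\Pi\prod_j\gamma_j\Big(\frac{u_j-w_j}\rho\Big)^2\dd w=1 .
\]
The other terms of $\mathcal T$ are negligible, so we may insert this identity.

Fix $w$, and write $\varphi_{j,\xi}=\varphi_{\rho,(w_j,\xi,\theta_j(w))}$ and
$W_j(\xi)=\langle a_j,\varphi_{j,\xi}\rangle$. Divide $\R/\Z$ into arcs $I$ of length
$\asymp\delta$. By Fourier inversion and Parseval's identity,
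\[
 a_j(n)\gamma_j\Big(\frac{n/T-w_j}\rho\Big)^2=\sum_If_{j,I}(n),\qquad
 f_{j,I}=\rho T\int_IW_j(\xi)\varphi_{j,\xi}\dd\xi,
\]
and $\|f_{j,I}\|_2^2\ll\rho\int_I|W_j|^2$.

We claim that $\mathcal T(\varphi_{1,\xi_1},\varphi_{2,\xi_2},\varphi_{3,\xi_3})$ is
negligible unless
\begin{equation}\label{eq:res}
 \|\xi_j-\xi_3+\partial_jS(w)\|\le T^\eps\delta\qquad(j=1,2).
\end{equation}
To see this, use \eqref{eq:kernel} and fix $\nu$ and $u_1+u_2+u_3$, both of size at most
$\delta$. Remove from the phase the linear function of $n_1,n_2$ whose coefficients
appear in \eqref{eq:res}. By the definition of $\theta_j$, what remains has first
derivatives $\ll\rho^2+\delta\ll\delta$ and second derivatives $\ll\rho/T\le\delta^2$ in
$n_1,n_2$. Its derivatives of order $k\ge3$ are $\ll T^{1-k}\le\delta^k$. The windows vary
on the scale $\rho T\ge1/\delta$. The claim follows by Poisson summation in $n_1,n_2$.

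Each arc $I_3$ thus interacts with $O(T^{2\eps})$ pairs $I_1,I_2$. We apply Lemma
\ref{lem:block} to each triple of arcs, and replace the sum over $I_3$ by
$\delta^{-1}\int\mathrm d\xi_3$. Since
$\rho^{-2}\delta^{-1}\rho^{1/2}(\rho\delta)^{3/2}=\delta^{1/2}$, we obtain, up to a
negligible error,
\begin{equation}\label{eq:M}
 \mathcal T(a_1,a_2,a_3)\ll T^{2\eps}\delta^{1/2}\int_\cM\prod_jM_j^{1/2},\qquad
 M_j=\frac1\delta\int_{|\beta|\le T^{2\eps}\delta}|W_j(\xi_j+\beta)|^2\dd\beta .
\end{equation}

We now construct vector valued sequences $\mathbf a_j$, independent of $(w,\xi)$, such that
\begin{equation}\label{eq:vec}
 M_j^{1/2}\ll\big|\langle\mathbf a_j,\varphi_{1/N,(w_j,\xi_j,\theta_j(w))}\rangle\big|
 +T^{-10},\qquad\|\mathbf a_j\|_6\ll T^\eps .
\end{equation}
If $\rho=1/N$, let $\mathbf a_j(n)$ be the function $\beta\mapsto a_j(n)e(-\beta n)$, in
the $L^2$ space of $\delta^{-1}\mathrm d\beta$ on $|\beta|\le T^{2\eps}\delta$.

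If $\rho=\delta>1/N$, expand $a_j$ in the continuous tight frame
\[
 \varphi'_{m,\beta}=\varphi_{1/N,(w_j+m/T,\,\xi_j+\beta,\,\theta_j(w))},\qquad
 m\in\Z,\ \beta\in\R/\Z .
\]
By Lemma \ref{lem:inner}, only $m\ll\rho T$ and $\beta\ll T^{2\eps}\delta$ make a
non-negligible contribution to $M_j$. For any sequence $f$ we have
$\int_0^1|\langle f,\varphi_{j,\xi}\rangle|^2\dd\xi\ll(\rho T)^{-1}\sum|f(n)|^2$. Applying
this to the truncated expansion gives
\[
 M_j\ll\frac1{\rho T\delta}\sum_{m\ll\rho T}\int_{\beta\ll T^{2\eps}\delta}
 |\langle a_j,\varphi'_{m,\beta}\rangle|^2\dd\beta+T^{-20}.
\]
The measure on the pairs $(m,\beta)$ in this formula has total mass $\ll T^{2\eps}$. Let
$\mathbf a_j(n)$ be the function $(m,\beta)\mapsto a_j(n+m)e(-\beta n)$ in its $L^2$
space. Then \eqref{eq:vec} holds, the second bound by Minkowski's inequality in $\ell^3$.

By Theorem \ref{thm:tri} and \eqref{eq:vec}, the integral in \eqref{eq:M} is
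$\ll T^{O(\eps)}$. This proves the proposition. \qed

\subsection{Proof of Theorem \ref{thm:main}}
Choose a smooth function $\chi$ on $\Gamma_\infty\backslash\mathbb H$, where
$\Gamma_\infty$ is the stabilizer of the cusp, whose translates under
$\Gamma_\infty\backslash\SL(2,\Z)$ sum to $1$. We can take $\chi$ supported in $y\ge1/2$
and equal to $1$ for $y\ge2$. Choose a smooth $\omega$ supported in $[1/4,1]$ with
$\sum_Y\omega(y/Y)=1$ for $y\ge1/2$, where $Y=1,2,4,\dots$. Unfolding and replacing $z$
by $Yz$ gives
\[
 \int_\X\psi\phi^3\dd\mu=\sum_Y\frac1Y\int_0^\infty\int_0^1\Psi_YF_Y^3\dd x\dd y,
\]
where $\Psi_Y(z)=\omega(y)y^{-1/2}(\chi\psi)(Yz)$ and $F_Y(z)=y^{-1/2}\phi(Yz)$.

By \eqref{eq:fourier}, the coefficients of $F_Y$ are $a(Yn)=\varrho\sqrt Y\lambda(n)$, and
they vanish off the multiples of $Y$. For $X\ge\pi T$ we have
$e^{\pi T/2}K_{iT}(X)\ll e^{-X/2}$. So the frequencies above $3T$ contribute
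$O(e^{-T}\|\psi\|_\infty)$ in total. We discard them, which leaves $O(\log T)$ values of
$Y$. By Lemma \ref{lem:six}, the truncated sequence has $\|a\|_6^3\ll T^\eps Y$, and this
cancels the factor $1/Y$.

Put $\Theta=\|\psi\|_\infty+[\psi]_{1/2}$. Since $z\mapsto Yz$ is an isometry, $\Psi_Y$ is
$O(\|\psi\|_\infty)$ and has Euclidean $\frac12$-H\"older seminorm $O(\Theta)$. Let
$\Psi^{(U)}$ be its convolution with a standard mollifier of width $1/U$. Then
\[
 \partial^\alpha\Psi^{(N)}\ll\|\psi\|_\infty N^{|\alpha|},\qquad
 \partial^\alpha(\Psi^{(2U)}-\Psi^{(U)})\ll\Theta U^{|\alpha|-1/2},\qquad
 \Psi_Y-\Psi^{(U)}\ll\Theta U^{-1/2}.
\]
Let $U=N,2N,4N,\dots$ run up to a final value $U_1\asymp T^{1-4\eps}$. By Proposition
\ref{prop:local}, the function $\Psi^{(N)}$ contributes
$\ll T^{-1/3+O(\eps)}\|\psi\|_\infty$, and each difference $\Psi^{(2U)}-\Psi^{(U)}$
contributes $\ll T^{-1/2+O(\eps)}\Theta$. By \eqref{eq:Ki}, the remainder contributes
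$\ll\Theta U_1^{-1/2}\|\phi\|_3^3\ll T^{-1/2+O(\eps)}\Theta$. Summing over $U$ and $Y$
completes the proof. \qed

\subsection{Proof of Theorem \ref{thm:balls} and Corollary \ref{cor:holder}}\label{sec:end}
Let $r\le1$. Two balls of radius $r$ with centres at distance $d$ have a symmetric
difference of relative area $O(d/r)$. Hence
\begin{equation}\label{eq:Ar}
 [A_rg]_\alpha\ll r^{-\alpha}\|g\|_\infty,\qquad
 [A_rg]_{1/2}\ll r^{\alpha-1/2}[g]_\alpha\qquad(0<\alpha\le1/2).
\end{equation}
The operator $A_r$ is self-adjoint. So with $g=\operatorname{sgn}A_r(\phi^3)$ we have
$\|A_r(\phi^3)\|_1=\int(A_rg)\phi^3\dd\mu$. The upper bound in Theorem \ref{thm:balls}
now follows from Theorem \ref{thm:main} and \eqref{eq:Ar}.

For the lower bound, integrate along geodesics and use the invariance of the Liouville
measure. With \eqref{eq:Ki} this gives
\[
 \|A_r(\phi^3)-\phi^3\|_1\le r\|\nabla(\phi^3)\|_1
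 \le3r\|\phi\|_4^2\|\nabla\phi\|_2\ll rT^{1+\eps/2}.
\]
Since $\mu(\X)=\pi/3$, H\"older's inequality gives $\|\phi\|_3^3\ge(3/\pi)^{1/2}$. This
proves Theorem \ref{thm:balls}.

Let $\|\psi\|_\infty+[\psi]_\alpha\le1$ and $r=1/T$. Then $|\psi-A_r\psi|\le T^{-\alpha}$.
We apply \eqref{eq:Ki} to this difference, and Theorem \ref{thm:main} with \eqref{eq:Ar}
to $A_r\psi$. The result is $\int\psi\phi^3\dd\mu\ll T^\eps(T^{-1/3}+T^{-\alpha})$, which
is the upper bound in Corollary \ref{cor:holder}.

Conversely, take $r=T^{-1-\eps}$ and $\psi=A_rg$, with $g$ as above. Then
$\int\psi\phi^3\dd\mu\gg1$, while $\|\psi\|_\infty\le1$ and
$[\psi]_\alpha\ll T^{\alpha+\eps}$. This gives the lower bound in Corollary
\ref{cor:holder}. With $\alpha=1/2$, it also shows that the exponent of $T^{-1/2}$ in
Theorem \ref{thm:main} is optimal. \qed

\end{document}
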